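\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}

\title{Factorization structures and toric orbifolds with second Betti number two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Veronese factorization structure, compatible polytope, constant scalar curvature, Futaki invariant, Sasaki--Einstein metric, K\"ahler--Ricci soliton}

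\begin{document}

\begin{abstract}
Factorization structures originate in the classification of extremal K\"ahler metrics on toric 4-orbifolds with second Betti number two. This article obtains the classification of constant scalar curvature metrics in every dimension. It shows that a K\"ahler class on a compact toric orbifold with second Betti number two contains such a metric if and only if its Futaki invariant vanishes, and it writes the metric down. The metric is separable for a Veronese factorization structure determined by the class, or is a limit of such metrics, and one contour formula covers all cases. With one more facet, the Futaki criterion fails in every dimension. It follows that every toric contact $(2m+1)$-manifold of Reeb type whose cone has $m+2$ facets carries an explicit Sasaki metric of constant scalar curvature, and that all toric Sasaki--Einstein metrics with $m+2$ facets are explicit. The same formula gives complete scalar-flat metrics on both sides of every weighted flip, Ricci-flat metrics on both sides of every weighted flop, and a shrinking K\"ahler--Ricci soliton for every weighted flip.
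\end{abstract}

\maketitle

This article solves the constant scalar curvature K\"ahler (cscK) equation on toric orbifolds with second Betti number two, explicitly and in every dimension. The solution comes from a factorization structure which is singled out by the K\"ahler class itself.

In complex dimension two the momentum polytope of such an orbifold is a quadrilateral. Legendre \cite{Leg1} proved that a labelled quadrilateral with vanishing Futaki invariant carries an explicit cscK metric. Apostolov, Calderbank and Gauduchon \cite{ACG2} then classified all extremal metrics on quadrilaterals, and devised factorization structures for this purpose. P\'u\v{c}ek \cite{Puc1} developed these structures in arbitrary dimension, and suggested that they should again lead to a classification on a suitable class of orbifolds. The local theory of the associated separable geometries is studied in \cite{AC,Puc2}, and families of compact examples appear in \cite{Bry,ACGT,ACGL}, but to our knowledge no such classification has been available beyond surfaces. The general existence theory does not provide one. Existence of a cscK metric is equivalent to a uniform version of K-stability \cite{CC,Li2,Tru}, which in general cannot be weakened to K-polystability \cite{Liu}. This is an inequality on an infinite-dimensional space, and it gives no formula for the metric.\\

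To see where the factorization structure comes from, recall that five general points of a plane lie on a unique conic. In \cite{Puc1} this is used to fit Veronese factorization structures to a quadrilateral. An $m$-dimensional toric orbifold with $b_2=2$ has a polytope with $m+2$ facets. The affine functions defining the facets, together with the constant function, give $m+3$ points of an $m$-dimensional projective space, and $m+3$ general points lie on a unique rational normal curve. This curve is the factorization curve of a Veronese factorization structure, and it provides separable coordinates on the polytope.

Our main result, Theorem~\ref{main}, says that these are the right coordinates. \emph{A K\"ahler class on a compact toric orbifold with $b_2=2$ contains a cscK metric if and only if its Futaki invariant vanishes, and the metric is then given by formula \eqref{potential}.} The only input to this formula is the partial fraction decomposition of one rational function. Proposition~\ref{sharp} shows that the Futaki criterion fails for $b_2=3$ in every dimension.

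In Sasaki geometry, the Reeb vector can always be chosen so that the Futaki invariant vanishes. Thus, by Theorem~\ref{sasaki}, \emph{every compact toric contact $(2m+1)$-manifold of Reeb type whose cone has $m+2$ facets carries an explicit Sasaki metric of constant scalar curvature}. These manifolds include all free quotients of $S^{2a-1}\times S^{2b-1}$ by a circle with weights $(p_1,\dots,p_a,-q_1,\dots,-q_b)$, where $p_i,q_j>0$ and $a,b\geq2$. Existence was known for $a=b=2$ \cite{Leg2}, and for $a=2$ with equal $q_j$ \cite{BT}. When $\sum p_i=\sum q_j$ the metric is Sasaki--Einstein. In that case its existence is due to Futaki, Ono and Wang \cite{FOW}, and explicit metrics were known for $a=2$, namely the spaces $Y^{p,q}$, $L^{p,q,r}$ and their higher-dimensional versions \cite{GMSW,CLPP,MS1}.

The cones over these manifolds are the bases of the weighted flips and flops. Theorem~\ref{flips} gives explicit complete scalar-flat metrics, Ricci-flat metrics and shrinking solitons on their small partial resolutions, for arbitrary weights. Metrics of these kinds for special weights, and on related bundles, appear in \cite{CO,MS2,AR,FIK,Li1,Cif}.\\

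The local form of our metrics is not new. Generically they are the orthotoric metrics of \cite{ACG1}, whose Einstein case also arises as a limit of Kerr--NUT--AdS metrics \cite{CLP}. What we prove is that they reach every polytope with $m+2$ facets and vanishing Futaki invariant, that they are then automatically positive definite, and that they survive all degenerations of the factorization curve. Positivity rests on the variation diminishing property of convolutions of exponentials, an idea which goes back to Schoenberg \cite{Sch}. For extremal metrics of non-constant scalar curvature our result is partial: Theorem~\ref{extremal} treats the equipoised labellings, and Question~\ref{question} concerns the others.

Section~\ref{s1} attaches the factorization curve to a polytope. Section~\ref{s2} constructs the metrics and computes their curvature. Section~\ref{s3} contains the classification and its consequences.

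\tableofcontents

\section{Polytopes with \texorpdfstring{$m+2$}{m+2} facets}\label{s1}

In this article $m\geq2$. We recall the facts from toric geometry which we use, and then put polytopes with $m+2$ facets into a normal form in which the factorization curve is visible.

\subsection{Labelled polytopes and toric K\"ahler metrics}

Let $\h$ be the space of affine functions on an $m$-dimensional real affine space. A \emph{labelled polytope} is a compact simple polytope $\Delta=\{L_k\geq0\}$ with a choice of one defining function $L_k\in\h$ for each facet. Compact toric symplectic orbifolds correspond to labelled polytopes together with a lattice containing the $dL_k$, and then $\Delta$ has $m+b_2$ facets \cite{LT}. The lattice plays no role below.

A \emph{symplectic potential} is a function $U$ on $\Delta$ such that $U-\frac12\sum L_k\log L_k$ is smooth up to the boundary, and such that the restriction of $U$ to the relative interior of each face, including $\Delta$ itself, has positive definite Hessian. Write $G=\operatorname{Hess}U$ and $H=G^{-1}$. In momentum and angle coordinates $(\mu,\vartheta)$,
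\begin{equation}\label{metric}
g=G(d\mu,d\mu)+H(d\vartheta,d\vartheta),\qquad \omega=\langle d\mu\wedge d\vartheta\rangle
\end{equation}
extends to a toric K\"ahler structure on the orbifold, and up to isomorphism all toric K\"ahler structures in the class arise in this way \cite{Abr1,ACGT,Apo}. The extension criterion is local, so it also applies to unbounded simple polyhedra. With $R=-\frac12H(d\log\det H)$, viewed as a vector field on $\Delta$, the Ricci form and the scalar curvature are
\begin{equation}\label{ricci}
\Ric=\langle dR\wedge d\vartheta\rangle,\qquad \Scal=2\operatorname{div}R,
\end{equation}
and $\ii\partial\bar\partial f=\frac12\langle d(H(df))\wedge d\vartheta\rangle$ for a function $f$ on $\Delta$.

Let $d\sigma$ be the measure on $\partial\Delta$ which equals $d\mu/dL_k$ on the $k$th facet. The \emph{extremal affine function} is the unique $\zeta\in\h$ for which
\begin{equation}\label{donaldson}
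\mathcal L(f)=2\int_{\partial\Delta}f\,d\sigma-\int_\Delta \zeta f\,d\mu
\end{equation}
vanishes on $\h$. The Futaki invariant vanishes on the torus if and only if $\zeta$ is constant, that is, if and only if $(\Delta,d\mu)$ and $(\partial\Delta,d\sigma)$ have the same barycentre. The metric \eqref{metric} is extremal if and only if $\Scal\in\h$. We use two facts about extremal metrics \cite{Don,Guan,Apo}.
\begin{itemize}
\item[(E1)] If $U$ is extremal, then $\Scal=\zeta$, and for each $\ell\in\h$ which changes sign on $\Delta$,
\[
\mathcal L(\max(\ell,0))=\int_{\Delta\cap\{\ell=0\}}H(d\ell,d\ell)\,\frac{d\mu}{d\ell}>0.
\]
\item[(E2)] Two extremal potentials on a labelled polytope differ by an affine function.
\end{itemize}

\subsection{Normal form}

Let $a,b\geq2$ and $a+b=m+2$. We call real numbers
\[
s_1\leq\dots\leq s_a<t_1\leq\dots\leq t_b
\]
\emph{nodes}. On $\R^{a+b}$, with coordinates $(u_1,\dots,u_a,v_1,\dots,v_b)$, we put
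\[
\tau=\sum u_i-\sum v_j,\qquad \beta=\sum t_jv_j-\sum s_iu_i,\qquad \beta_2=\sum t_j^2v_j-\sum s_i^2u_i,
\]
and
\begin{equation}\label{normalform}
\Delta=\{u\geq0,\ v\geq0,\ \tau=0,\ \beta=1\}.
\end{equation}
The vertices of $\Delta$ are the points with $u_i=v_j=1/(t_j-s_i)$ and all other coordinates zero. Hence $\Delta$ is a simple $m$-dimensional polytope with $m+2$ facets. Its labellings are given by $u_i/p_i$ and $v_j/q_j$ for positive numbers $p_i,q_j$, and we refer to $(p,q)\in\R^{m+2}$ as \emph{the labels}.

\begin{lemma}\label{normal}
Every labelled $m$-dimensional polytope with $m+2$ facets is of the form \eqref{normalform}, for some nodes and labels.
\end{lemma}
\begin{proof}
The $m+2$ defining functions span $\h$, so they satisfy one linear relation up to scale. Suppose that $L_k$ does not occur in it. Then the other $m+1$ functions vanish on a line in $\h^*$ on which $L_k\neq0$. This gives a point of the polytope on $m+1$ facets, contradicting simplicity. Both signs occur among the coefficients because the polytope has an interior point. Each sign occurs at least twice, because a positive combination of the other functions does not define a facet.

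The relation is therefore $\sum_{i=1}^ap_iL_i=\sum_{j=1}^bq_jL'_j$ with $p_i,q_j>0$ and $a,b\geq2$. Put $u_i=p_iL_i$ and $v_j=q_jL_j'$, and write the constant function $1$ as $\sum t_jv_j-\sum s_iu_i$. By compactness this function is positive on each edge of the cone $\{u,v\geq0,\ \tau=0\}$, so $s_i<t_j$ for all $i,j$. It remains to reorder the indices.
\end{proof}

For fixed nodes, $d\sigma$ equals $p_i\,d\mu/du_i$ or $q_j\,d\mu/dv_j$ on the respective facets. So $d\sigma$, $\zeta$ and $\mathcal L$ depend linearly on $(p,q)$, and we extend them linearly to all of $\R^{m+2}$.

\begin{lemma}\label{onto}
The linear map $\R^{m+2}\to\h$, $(p,q)\mapsto\zeta$, is surjective. In particular, the labels with constant $\zeta$ form a $2$-dimensional subspace.
\end{lemma}
\begin{proof}
If $f\in\h$ is $L^2$-orthogonal to the image, then its integral over each facet vanishes. The divergence theorem gives $\int_\Delta df\,d\mu=0$. Thus $f$ is constant, and hence zero.
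\end{proof}

Alongside $\Delta$ we consider the unbounded simple polyhedron $\Delta_\tau\subset\{u,v\geq0\}$ on which $\tau$ takes a fixed positive value, denoted by the same letter. It is labelled in the same way. To treat both at once, we set $I_-=[s_1,s_a]$ and
\[
n=m,\quad I_+=[t_1,t_b]\quad\text{for }\Delta,\qquad\qquad n=m+1,\quad I_+=[t_1,\infty)\quad\text{for }\Delta_\tau.
\]
Thus $n$ is the dimension of the polyhedron.

\subsection{The factorization curve}

Define
\begin{equation}\label{psi}
\psi(x)=\sum_{i=1}^a\frac{u_i}{x-s_i}+\sum_{j=1}^b\frac{v_j}{t_j-x}
=\frac{\tau}{x}-\frac{\beta}{x^2}-\frac{\beta_2}{x^3}-\cdots,
\end{equation}
where the expansion is at infinity. For fixed $x$ this is an affine function on the polyhedron, whose differential we denote by $d\psi(x)$. At a fixed point of the polyhedron it is a rational function of $x$, whose derivative we denote by $\psi'$. With
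\[
P(x)=\prod(x-s_i),\qquad Q(x)=\prod(t_j-x),
\]
the expansion gives
\begin{equation}\label{Pi}
PQ\,\psi=c\,\Pi,\qquad \Pi(x)=\prod_{k=1}^n(x-x_k),
\end{equation}
where $c=(-1)^{b+1}$ on $\Delta$ and $c=(-1)^b\tau$ on $\Delta_\tau$. Comparing the next coefficient gives
\begin{equation}\label{trace}
\sum x_k=\text{const}-\beta_2\quad\text{on }\Delta,\qquad\quad \sum x_k=\text{const}+\beta/\tau\quad\text{on }\Delta_\tau.
\end{equation}

\begin{lemma}\label{zeros}
At each point of $\Delta$ or $\Delta_\tau$, the finite zeros of $\psi$ are simple and lie in $I_-\cup I_+$. The derivative $\psi'$ is negative at the zeros in $I_-$ and positive at the zeros in $I_+$. There is exactly one zero between consecutive poles in $I_-$, and exactly one between consecutive poles in $I_+$. The only other zero occurs on $\Delta_\tau$ when $v\neq0$, and lies to the right of all poles.
\end{lemma}
\begin{proof}
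Between consecutive poles in $I_-$ the function goes from $+\infty$ to $-\infty$, and between consecutive poles in $I_+$ it goes from $-\infty$ to $+\infty$. On $\Delta_\tau$ with $v\neq0$, it goes from $-\infty$ to positive values to the right of the last pole. On $\Delta$ we have $u\neq0$ and $v\neq0$, and $\psi$ vanishes to order two at infinity. On $\Delta_\tau$ we have $u\neq0$, and $\psi$ vanishes to order one at infinity. In both cases the zeros already found are as many as the poles.
\end{proof}

If the nodes are distinct, a point is determined by the residues of $\psi$. So $\Pi$ identifies the affine span of the polyhedron with the space of monic polynomials of degree $n$, and the roots $x_1<\dots<x_n$ are coordinates on the interior.

\begin{rem}\label{veronese}
For distinct nodes, $x\mapsto P(x)Q(x)\psi(x)$ is a polynomial of degree $m$ whose coefficients form a basis of $\h$. It defines a rational normal curve in $\mathbb P(\h)$ which passes through $u_i$ at $x=s_i$, through $v_j$ at $x=t_j$, and through $\beta$ at $x=\infty$. It is the only such curve through these $m+3$ points \cite[Theorem 1.18]{Har}. In the language of \cite{Puc1}, $\Delta$ is compatible with a Veronese factorization structure, its chart $\beta$ lies on the factorization curve, and $x_1,\dots,x_m$ are the separable coordinates. When nodes coincide the curve degenerates, but \eqref{psi} still makes sense.
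\end{rem}

\section{Separable geometries}\label{s2}

This section constructs a K\"ahler metric on $\Delta$ or $\Delta_\tau$ from two functions of one variable. We give its potential by a contour integral, since in this form neither the boundary of the polyhedron nor coinciding nodes need separate treatment. We then choose the two functions and compute the curvature.

\subsection{The symplectic potential}

\begin{defn}
A \emph{profile} is a pair of real-analytic functions $r_-$ and $r_+$, defined near $I_-$ and $I_+$ respectively. Its \emph{labels} are $p_i=r_-(s_i)$ and $q_j=r_+(t_j)$. It is \emph{positive} if $r_\pm>0$ on $I_\pm$. We write $r$ for the function which equals $r_\pm$ on $I_\pm$.
\end{defn}

Fix a positive profile and a compact convex subset $K$ of the polyhedron with non-empty interior. For $\Delta$ we take $K=\Delta$. By Lemma~\ref{zeros}, the nodes and the zeros of $\psi$ over $K$ lie in $I_-$ and in a compact subinterval of $I_+$. Let $\gamma_-$ and $\gamma_+$ be the positively oriented boundaries of disjoint thin closed rectangles around these two intervals, on which $r_-$ and $r_+$ are holomorphic and without zeros. Parametrise $\gamma_\pm$ by $[0,1]$. Then $\psi$ has no zeros on the simply connected set $K\times[0,1]$, so it has a smooth logarithm there. We define
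\begin{equation}\label{potential}
U=\sum_i\frac{u_i\log u_i}{2p_i}+\sum_j\frac{v_j\log v_j}{2q_j}
+\operatorname{Re}\frac1{4\pi\ii}\left(\int_{\gamma_+}\frac{\psi\log\psi}{r_+}\,dx-\int_{\gamma_-}\frac{\psi\log\psi}{r_-}\,dx\right).
\end{equation}

\begin{proposition}\label{ispotential}
Up to affine functions, $U$ does not depend on the choices made, and it defines a symplectic potential on $\Delta$ or $\Delta_\tau$ with the labels of the profile.
\end{proposition}
\begin{proof}
The integrals are smooth on $K$, and the two sums differ from $\frac12\sum L_k\log L_k$ by an affine function. So the smoothness condition holds.

Fix a face, possibly the whole polyhedron. Let $w_k$ be those coordinates $u_i,v_j$ which do not vanish identically on it. Group them into classes $J$ with a common node $z_J$, and put $w_J=\sum_{k\in J}w_k$. The Hessian of $\psi\log\psi$ is $(d\psi)^2/\psi$. At an interior point of the face, this function of $x$ has a simple pole at $z_J$, with residue $dw_J^2/w_J$ if $z_J\in I_-$ and $-dw_J^2/w_J$ if $z_J\in I_+$. At a zero $x$ of $\psi$ it has residue $(d\psi(x))^2/\psi'(x)$. The residue theorem and the signs in Lemma~\ref{zeros} show that the Hessian of $U$ along the face is
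\begin{equation}\label{hessian}
G=\sum_{\psi(x)=0}\frac{(d\psi(x))^2}{2\,|\psi'(x)|\,r(x)}
+\sum_J\frac1{2\,r(z_J)}\left(\sum_{k\in J}\frac{dw_k^2}{w_k}-\frac{dw_J^2}{w_J}\right).
\end{equation}
This does not involve the choices. In particular, on $\Delta_\tau$ the functions obtained from an exhaustion by sets $K$ patch together after adding affine functions.

Each term of \eqref{hessian} is positive semidefinite, by the Cauchy--Schwarz inequality in the second sum. Let $\dot w$ be a tangent vector to the face with $G(\dot w,\dot w)=0$, and put $\dot\psi=d\psi(\dot w)$. Then $\dot\psi$ vanishes at every zero of $\psi$, and has at most simple poles, all among those of $\psi$. The leading coefficient of $\psi$ at infinity is constant on the polyhedron, so $\dot\psi/\psi$ is entire and vanishes at infinity. Hence $\dot\psi=0$, that is, $\dot w_J=0$ for all $J$. Equality in the Cauchy--Schwarz inequality makes $\dot w_k/w_k$ constant on each class, and so $\dot w=0$.
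\end{proof}

Suppose that the nodes are distinct. Then the second sum in \eqref{hessian} vanishes. We have $d\psi(x_k)=-\psi'(x_k)\,dx_k$ and, by \eqref{Pi}, $\psi'(x_k)=cD_k/(PQ)(x_k)$, where $D_k=\prod_{l\neq k}(x_k-x_l)$. Hence on the interior
\begin{equation}\label{orthotoric}
G=\sum_{k=1}^n\frac{D_k}{A_k(x_k)}\,dx_k^2,\qquad
A_k=A_\pm:=\pm\frac{2}{c}\,PQ\,r_\pm\quad\text{for }x_k\in I_\pm.
\end{equation}
This is the orthotoric metric of \cite{ACG1}, that is, the separable K\"ahler geometry of the Veronese factorization structure in a chart lying on the factorization curve.

\subsection{Profiles from partial fractions}

The profiles we need are the two halves of $\lambda/(PQ)$, for a suitable function $\lambda$. To control their signs we write them as Laplace transforms. Let
\[
\rho(y)=\int_{\{u,v\geq0,\ \tau=y\}}e^{-\beta}\,\frac{du\,dv}{d\tau},\qquad y\in\R.
\]
This function is positive, and it is log-concave by Pr\'ekopa's theorem \cite{Pre}, being a marginal of a log-concave function. By Fubini's theorem,
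\begin{equation}\label{laplace}
\int_\R e^{-xy}\rho(y)\,dy=\frac1{P(x)Q(x)},\qquad s_a<\operatorname{Re}x<t_1.
\end{equation}
Since $PQ$ has degree at least four, $\rho$ is of class $C^2$. Inverting the partial fraction decomposition of $1/(PQ)$ shows that on $y\geq0$ the function $\rho$ is a combination of the $y^ke^{s_iy}$, with $k$ less than the multiplicity of $s_i$. On $y\leq0$ the same holds with the $t_j$.

We consider two kinds of function $\lambda$, and attach a function $h$ to each:
\[
\lambda=\lambda_0+\lambda_1x,\quad h=\lambda_0\rho+\lambda_1\rho',\qquad\text{or}\qquad
\lambda=\lambda_0e^x,\quad h(y)=\lambda_0\rho(y+1).
\]
In both cases the transform \eqref{laplace} of $h$ is $\lambda/(PQ)$. We define
\begin{equation}\label{rlambda}
r^\lambda_-(x)=\int_{-\infty}^0e^{-xy}h(y)\,dy,\qquad r^\lambda_+(x)=\int_0^\infty e^{-xy}h(y)\,dy,\qquad \kappa=h(0).
\end{equation}
These functions are holomorphic for $\operatorname{Re}x<t_1$ and $\operatorname{Re}x>s_a$ respectively. From the form of $\rho$ on $y\geq0$ we see that $Pr_+^\lambda$ is a polynomial, and
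\begin{equation}\label{split}
r^\lambda_-+r^\lambda_+=\frac{\lambda}{PQ},\qquad r_+^\lambda=\frac\kappa x+O(x^{-2})\quad\text{as }x\to\infty.
\end{equation}
Thus $r^\lambda_+$ is the sum of the principal parts of $\lambda/(PQ)$ at the $s_i$. It can be written as a contour integral around $I_-$, so $r^\lambda_\pm$ and $\kappa$ depend continuously on the nodes. For affine $\lambda$, the function $r^\lambda_-$ is likewise the sum of the principal parts at the $t_j$.

\begin{lemma}\label{labels}
For $y\in\R$ put $\mathsf m(y)=\int_{\{u,v\geq0,\ \tau=y\}}(u,v)\,e^{-\beta}\,du\,dv/d\tau\in\R^{a+b}$. The labels of $r^\lambda$ are $\lambda_0\mathsf m(0)+\lambda_1\mathsf m'(0)$ if $\lambda=\lambda_0+\lambda_1x$, and $\lambda_0\mathsf m(1)$ if $\lambda=\lambda_0e^x$. In the first case,
\begin{equation}\label{sum}
\sum p_i-\sum q_j=\lambda_1\rho(0).
\end{equation}
\end{lemma}
\begin{proof}
The components of $\mathsf m(y)$ are
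\[
\int_{-\infty}^0e^{-s_iy'}\rho(y+y')\,dy'\qquad\text{and}\qquad\int_0^\infty e^{-t_jy'}\rho(y+y')\,dy'.
\]
Indeed, both descriptions have the transforms $1/((x-s_i)PQ)$ and $1/((t_j-x)PQ)$. Comparison with \eqref{rlambda} gives the labels. Finally $\tau(\mathsf m(y))=y\rho(y)$, which gives \eqref{sum}.
\end{proof}

The next lemma is the reason why no stability condition appears in the classification.

\begin{lemma}\label{positivity}
Let $\lambda$ be affine, and suppose that the labels of $r^\lambda$ are positive. Then $\kappa>0$, $r_-^\lambda>0$ on $(-\infty,s_a]$, and $r_+^\lambda>0$ on $[t_1,\infty)$.
\end{lemma}
\begin{proof}
Since $\rho$ is log-concave, $h/\rho=\lambda_0+\lambda_1(\log\rho)'$ is monotone. The substitution $(x,y)\mapsto(-x,-y)$ interchanges the two sides, so we may assume that it is non-increasing.

If $h(0)\leq0$, then $h\leq0$ on $[0,\infty)$, and so $q_1=r_+^\lambda(t_1)\leq0$, a contradiction. Hence $\kappa>0$ and $h>0$ on $(-\infty,0]$, which gives $r^\lambda_->0$. If $h\geq0$ on $[0,\infty)$, then $r_+^\lambda>0$ as well. Otherwise there is $y_0>0$ such that $(y_0-y)h(y)\geq0$ for all $y$. Then
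\[
\frac{d}{dx}\left(e^{xy_0}r_+^\lambda(x)\right)=\int_0^\infty(y_0-y)\,e^{x(y_0-y)}h(y)\,dy\geq0,
\]
and $r^\lambda_+(t_1)>0$ implies that $r^\lambda_+>0$ on $[t_1,\infty)$.
\end{proof}

\subsection{Curvature}

For $\varepsilon\in\R$, let $r^{\lambda,\varepsilon}$ denote the profile $(r_-^\lambda+\varepsilon,\ r_+^\lambda-\varepsilon)$.

\begin{proposition}\label{curvature}
Suppose that $r^{\lambda,\varepsilon}$ is positive, and consider the metric with potential \eqref{potential}.
\begin{enumerate}
\item[(i)] On $\Delta$, let $\lambda$ be affine. Then $\Scal-2(m+1)(m+2)\varepsilon\beta_2$ is constant. If $\varepsilon=0$, then $\Scal=2m(m+1)\kappa$. If moreover $\lambda$ is constant, then $\Ric=(m+1)\kappa\,\omega$.
\item[(ii)] On $\Delta_\tau$, let $\varepsilon=0$. If $\lambda$ is affine, then $\Scal=0$. If $\lambda$ is constant, then $\Ric=0$. If $\lambda=\lambda_0e^x$, then $\Ric+\ii\partial\bar\partial(\beta/\tau)=(\kappa/\tau)\,\omega$.
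\end{enumerate}
\end{proposition}
\begin{proof}
First let the nodes be distinct. We follow the computation of \cite{ACG1}. The Jacobian $\mathcal J$ of the momentum coordinates with respect to the $x_k$ is a constant multiple of the Vandermonde determinant. So $\mathcal J^2$ is a constant multiple of $\prod D_k$, and $\mathcal J/D_k$ does not depend on $x_k$. By \eqref{orthotoric}, $\det H$ is a constant multiple of $\prod A_k(x_k)$, and \eqref{ricci} gives
\begin{equation}\label{RS}
R=-\frac12\sum_k\frac{A_k'(x_k)}{D_k}\,\partial_{x_k},\qquad \Scal=-\sum_k\frac{A_k''(x_k)}{D_k}.
\end{equation}
By \eqref{split}, $A_+-A_-=2\lambda/c$, and $A_+$ is a polynomial. On $\Delta$ it has the form $2\varepsilon x^{m+2}+\cdots$, and the form $-2\kappa x^{m+1}+\cdots$ if $\varepsilon=0$. On $\Delta_\tau$, with $\varepsilon=0$, it has the form $(2\kappa/\tau)x^n+\cdots$.

If $\lambda$ is affine, then $A_k''=A_+''$ for all $k$. The Vandermonde identities say that $\sum_kx_k^d/D_k$ equals $0$ for $0\leq d\leq n-2$, equals $1$ for $d=n-1$, and equals $\sum x_k$ for $d=n$. Together with \eqref{trace} they give all claims about $\Scal$.

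For the remaining claims we use $\Pi$ as the momentum coordinate, so that $\partial_{x_k}$ is the vector $-\Pi(x)/(x-x_k)$. If $B$ is a polynomial of degree at most $n$ whose coefficient of $x^n$ is $B_n$, Lagrange interpolation gives
\begin{equation}\label{lagrange}
-\frac12\sum_k\frac{B(x_k)}{D_k}\,\partial_{x_k}=\frac12\,(B-B_n\Pi).
\end{equation}
If $\lambda$ is constant, then $A_k'=A_+'$ for all $k$, and \eqref{lagrange} with $B=A'_+$ gives $\Ric=-\frac12B_n\,\omega$. Here $B_n=-2(m+1)\kappa$ on $\Delta$, and $B_n=0$ on $\Delta_\tau$. If $\lambda=\lambda_0e^x$, then $B=A_k'-A_k$ does not depend on $k$, and $B_n=-2\kappa/\tau$. By \eqref{trace}, the left-hand side of \eqref{lagrange} is then $R+\frac12H(d\beta/\tau)$. This gives the soliton equation.

Now let the nodes be arbitrary, and approximate them by distinct nodes, keeping $\lambda$ and $\varepsilon$ fixed. Near a given interior point, the same contours serve for all nearby nodes. The profiles converge uniformly on the two rectangles, and so stay positive on their real parts. Hence the Hessians of \eqref{potential} converge with all derivatives. The limit is positive definite by Proposition~\ref{ispotential}, so the identities pass to the limit.
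\end{proof}

\section{Canonical metrics}\label{s3}

This section shows that the profiles of Section~\ref{s2} realise all the labels they could be expected to. We treat cscK metrics first, then Sasaki metrics, extremal metrics and complete metrics.

\subsection{Constant scalar curvature}

\begin{thm}\label{main}
Let a labelled $m$-dimensional polytope with $m+2$ facets be given in the normal form \eqref{normalform}, with labels $(p,q)$. The following are equivalent.
\begin{enumerate}
\item[(i)] It admits a symplectic potential of constant scalar curvature.
\item[(ii)] Its Futaki invariant vanishes.
\item[(iii)] There is an affine function $\lambda$ such that $p_i=r_-^\lambda(s_i)$ and $q_j=r_+^\lambda(t_j)$ for all $i,j$.
\end{enumerate}
In this case $\lambda$ is unique, and up to an affine function the only such potential is \eqref{potential} with the profile $r^\lambda$. It is K\"ahler--Einstein if $\sum p_i=\sum q_j$.

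In particular, a K\"ahler class on a compact toric orbifold with $b_2=2$ contains a cscK metric if and only if its Futaki invariant vanishes.
\end{thm}
\begin{proof}
Condition (i) implies (ii) by (E1). If (iii) holds, then $r^\lambda$ is positive by Lemma~\ref{positivity}, and Propositions~\ref{ispotential} and~\ref{curvature} give (i).

It remains to show that (ii) implies (iii). Fix the nodes, and consider the linear map which sends an affine function $\lambda$ to the labels of $r^\lambda$. The labels of $r^1$ are positive, so by \eqref{sum} this map is injective. For $\lambda$ close to $1$ the labels are still positive, so by what we have just proved they have constant $\zeta$. By linearity, the whole image has constant $\zeta$. The image is $2$-dimensional, and by Lemma~\ref{onto} so is the space of all labels with constant $\zeta$. Hence the two spaces coincide, which proves (iii) and the uniqueness of $\lambda$.

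The potential is unique by (E2). If $\sum p_i=\sum q_j$, then $\lambda$ is constant by \eqref{sum}, and Proposition~\ref{curvature} applies. The last assertion follows from Lemma~\ref{normal}, since the Futaki invariant of any class containing a cscK metric vanishes.
\end{proof}

\begin{example}
Take $m=4$, $s=(-3,-2,-1)$, $t=(1,2,3)$ and $\lambda=120$. Then
\[
r_-^\lambda=\frac{x^2-6x+10}{Q(x)},\qquad r_+^\lambda=\frac{x^2+6x+10}{P(x)},\qquad A_\pm=-2\,(x^5-15x^3+74x\mp60).
\]
The labels are $p=\frac1{120}(37,52,85)$ and $q=\frac1{120}(85,52,37)$. All data are rational, and we obtain a compact K\"ahler--Einstein orbifold of complex dimension four with $\Scal=40$. Its polytope is combinatorially a product of two triangles.
\end{example}

The number of facets in Theorem~\ref{main} cannot be increased.

\begin{proposition}\label{sharp}
In every complex dimension $m\geq2$ there is a compact toric orbifold with $b_2=3$, and a K\"ahler class on it with vanishing Futaki invariant, which contains no toric cscK metric.
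\end{proposition}
\begin{proof}
For $w\in\R^{m-1}$ write $\bar w=\sum w_i$. For rational $\eta\in(0,1)$, the inequalities
\[
w_i\geq0,\qquad \bar w\leq1,\qquad |z|\leq1+\bar w,\qquad z\leq1-\eta+2\bar w
\]
define a simple polytope with $m+3$ facets in the space of $(z,w)$. Call the three facets $\bar w=1$ and $z=\pm(1+\bar w)$ \emph{heavy}. Their barycentres, and the barycentre of the polytope, lie in the plane fixed by permutations of the $w_i$, on which we use the coordinates $(z,\bar w)$.

For $\eta=0$ the heavy facets have barycentres $(0,1)$ and $(\pm(2-\frac1m),1-\frac1m)$. The polytope has barycentre $(0,\bar w_0)$ with $1-\frac1m<\bar w_0<1$, because its width $2(1+\bar w)$ increases with $\bar w$. This point is interior to the triangle spanned by the other three. We fix a small $\eta>0$ for which this remains true.

Choosing labels amounts to choosing the masses of the facets. Give each of the other $m$ facets a small rational mass $\delta>0$. Then give the heavy facets the rational masses, with sum $1$, for which the two barycentres agree. These masses have positive limits as $\delta\to0$. We obtain a toric orbifold for which $\zeta$ is a constant, bounded below by a positive number independent of $\delta$.

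The vertex $(1-\eta,0)$ lies on no heavy facet. Choose an affine function $\ell$ which is positive at this vertex and negative on the heavy facets. Then $\mathcal L(\max(\ell,0))<0$ for small $\delta$, and (E1) excludes a solution.
\end{proof}

\subsection{Sasaki geometry}

A compact toric contact $(2m+1)$-manifold of Reeb type is determined by its labelled moment cone $C$ \cite{Ler}. Its toric Reeb vectors are the interior points $\beta$ of the dual cone. The compatible toric Sasaki metrics with Reeb vector $\beta$ correspond to the symplectic potentials of the labelled polytope $C\cap\{\beta=1\}$, and the transversal K\"ahler metric is \eqref{metric}, up to a constant factor \cite{MSY,Abr2,Leg2}.

If $C$ has $m+2$ facets, then $C=\{u,v\geq0,\ \tau=0\}$ by Lemma~\ref{normal}. The labels $(p,q)$ are now fixed, and choosing $\beta$ amounts to choosing the nodes, up to a common translation and reordering. The following lemma is due to Legendre \cite{Leg2}, and to Martelli, Sparks and Yau \cite{MSY} in the Einstein case. We include the short proof.

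\begin{lemma}\label{reeb}
For any positive $(p,q)$ there is $\beta$ such that the Futaki invariant of $C\cap\{\beta=1\}$ vanishes.
\end{lemma}
\begin{proof}
Let $V(\beta)=\int_Ce^{-\beta}$ and $S(\beta)=\int_{\partial C}e^{-\beta}d\sigma$, where $d\sigma$ is defined by the labels as before. The function $S^{m+1}/V^m$ is homogeneous of degree zero. Integration along rays shows that $-dV/((m+1)V)$ is the barycentre of $C\cap\{\beta=1\}$, and that $-dS/(mS)$ is the barycentre of its boundary. So it suffices to find a critical point of $S^{m+1}/V^m$.

Fix an interior point $e$ of $C$, and restrict to the bounded open convex set of Reeb vectors with $\beta(e)=1$. The divergence theorem for the constant vector field $e$ gives $V\leq S\max_kL_k(e)$. Hence $S^{m+1}/V^m$ is at least a positive constant times $V$, which tends to infinity at the boundary of this set. Thus the minimum is attained.
\end{proof}

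\begin{thm}\label{sasaki}
Let $N$ be a compact toric contact $(2m+1)$-manifold of Reeb type whose moment cone has $m+2$ facets. Then $N$ admits a compatible toric Sasaki metric of constant scalar curvature. The Reeb vectors of such metrics are exactly those with vanishing Futaki invariant, and each such metric is given by \eqref{potential} with a profile $r^\lambda$, $\lambda$ affine. If $\sum p_i=\sum q_j$, the metric is Sasaki--Einstein after rescaling the Reeb vector.
\end{thm}
\begin{proof}
Combine Lemma~\ref{reeb} with Theorem~\ref{main}. In the last case the transversal metric is K\"ahler--Einstein with positive Einstein constant, since $\kappa>0$.
\end{proof}

The condition $\sum p_i=\sum q_j$ says that the defining functions of the facets lie in an affine hyperplane of $\h$, which is necessary for a toric Sasaki--Einstein metric \cite{MSY}. So Theorem~\ref{sasaki} describes all such metrics with $m+2$ facets. Their nodes are found from the algebraic equations $r^\lambda_-(s_i)=p_i$, $r^\lambda_+(t_j)=q_j$ with $\lambda$ constant.

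\begin{example}
Let $m=2$, $s_1=s_2=0$, $t_j=1/e_j$ and $\lambda=t_1t_2$. Then $r_+^\lambda=x^{-2}+(e_1+e_2)x^{-1}$, and
\[
p_1=p_2=e_1^2+e_1e_2+e_2^2,\qquad q_1=e_1(2e_1+e_2),\qquad q_2=e_2(2e_2+e_1).
\]
The labels $(k,k;k+l,k-l)$ of $Y^{k,l}$ lead to a quadratic equation for $e_1/e_2$ with discriminant $4k^2-3l^2$. This recovers the criterion of \cite{GMSW} for quasi-regularity. At the other extreme, $p=(1,2,8)$ and $q=(1,3,7)$ give a smooth Sasaki--Einstein quotient of $S^5\times S^5$. Equal nodes have equal labels, so its nodes are distinct and its transversal metric is orthotoric.
\end{example}

\subsection{Extremal metrics}

The function $\beta_2$ takes the values $s_i+t_j$ at the vertices of $\Delta$. In this subsection we assume that it is not constant on $\Delta$, which excludes only affine products of two simplices. We call the labels \emph{equipoised} if $\zeta$ is a linear combination of $\beta$ and $\beta_2$. For distinct nodes this says that $\zeta$ lies on the tangent line to the factorization curve at $\beta$. For $m=2$ it is the condition of the same name in \cite{Leg1}.

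\begin{thm}\label{extremal}
Equipoised labels are the labels of $r=r^{\lambda,\varepsilon}$ for a unique affine $\lambda$ and a unique $\varepsilon\in\R$. For positive equipoised labels the following are equivalent.
\begin{enumerate}
\item[(i)] There is an extremal symplectic potential.
\item[(ii)] $\mathcal L(\max(\psi(x),0))>0$ for every $x\in I_-\cup I_+$ which is not a node.
\item[(iii)] The profile $r$ is positive.
\end{enumerate}
The extremal potential is then \eqref{potential}.
\end{thm}
\begin{proof}
For $(\lambda,\varepsilon)$ close to $(1,0)$ the profile is positive. By Proposition~\ref{curvature} and (E1), $\zeta-2(m+1)(m+2)\varepsilon\beta_2$ is then constant. By linearity this holds for all $(\lambda,\varepsilon)$. So the labels determine $\varepsilon$, and hence $\lambda$. The equipoised labels form a $3$-dimensional space by Lemma~\ref{onto}, which proves the first claim.

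Condition (iii) implies (i) by Proposition~\ref{curvature}. Let $x$ be as in (ii). The function $\psi(x)$ takes the values $1/((x-s_i)(t_j-x))$ at the vertices, so it changes sign on $\Delta$. Thus (i) implies (ii) by (E1).

For a positive profile, \eqref{hessian} writes $G$ at an interior point as a sum of exactly $m$ squares, since a class $J$ contributes a form of rank $|J|-1$. The corresponding linear forms are therefore orthonormal. Hence $H(d\psi(x),d\psi(x))=2|\psi'(x)|\,r(x)$ on the hyperplane $\psi(x)=0$. By (E1),
\[
\mathcal L(\max(\psi(x),0))=r(x)\int_{\Delta\cap\{\psi(x)=0\}}2\,|\psi'(x)|\,\frac{d\mu}{d\psi(x)}.
\]
The integral is positive and does not depend on the profile. Both sides are linear in $(\lambda,\varepsilon)$, so the identity holds for all $(\lambda,\varepsilon)$. As $r$ is positive at the nodes, (ii) implies (iii).
\end{proof}

For $m=2$, the remaining labels are handled in \cite{ACG2} by allowing a chart which does not lie on the factorization curve. For larger $m$ the equipoised labels have codimension $m-1$, and our method says nothing about the others.

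\begin{question}\label{question}
Let $m\geq3$. Is the existence of an extremal metric on an arbitrary labelled polytope with $m+2$ facets decided by the functions $\max(\ell,0)$, $\ell\in\h$?
\end{question}

\subsection{Flips and flops}

Let $p_i,q_j$ be positive integers without a factor common to all of them. For $\tau\neq0$, let $M_\tau$ be the symplectic quotient of $\C^{a+b}$ at level $\tau$ by the circle with weights $(p,-q)$. For $\tau>0$ it is the total space of $\bigoplus\mathcal O(-q_j)$ over the weighted projective space $\mathbb P(p)$, and its labelled polyhedron is $\Delta_\tau$. For $\tau<0$ the roles of $p$ and $q$ are interchanged. The two sides are related by a flop if $\sum p_i=\sum q_j$, and by a flip otherwise.

\begin{thm}\label{flips}
For all weights and all $\tau\neq0$, formula \eqref{potential} gives the following complete K\"ahler metrics on the orbifold $M_\tau$.
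\begin{enumerate}
\item[(i)] A scalar-flat metric, which is Ricci-flat if $\sum p_i=\sum q_j$.
\item[(ii)] A shrinking gradient K\"ahler--Ricci soliton, if $(\sum p_i-\sum q_j)\,\tau>0$.
\end{enumerate}
\end{thm}
\begin{proof}
By symmetry we may assume that $\tau>0$.

(i) Lemma~\ref{reeb} and Theorem~\ref{main} give nodes and an affine $\lambda$ such that $r^\lambda$ has labels $(p,q)$. By Lemma~\ref{positivity}, $\kappa>0$ and the profile is also positive for $\Delta_\tau$. Propositions~\ref{ispotential} and~\ref{curvature} give the metric, and \eqref{sum} gives the Ricci-flat case.

(ii) Put $d=\sum p_i-\sum q_j>0$, so that $e=(p,q)/d$ is an interior point of $\Delta_1$. Following Tian and Zhu \cite{TZ}, consider
\[
\beta\mapsto\log\int_{\Delta_1}e^{-\beta}+\beta(e)
\]
on the set of $\beta$ with $\max s_i<\min t_j$, taken modulo translation of the nodes. It tends to infinity at the boundary of this set, where the integral diverges. It also tends to infinity as $\beta\to\infty$, because $\Delta_1$ contains a ball around $e$. At a minimum we have $\mathsf m(1)=\rho(1)\,e$. By Lemma~\ref{labels}, the profile of $\lambda=d\,e^x/\rho(1)$ has labels $(p,q)$. It is positive because $h>0$, and $\kappa=d$. Proposition~\ref{curvature} gives the soliton equation, with the Killing potential $\beta/\tau$ and the positive constant $d/\tau$.

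It remains to examine both metrics at infinity. The function $\beta$ is proper and bounded below on $\Delta_\tau$. All roots of $\Pi$ except the largest are bounded, so $x_n=\beta/\tau+O(1)$ by \eqref{trace}. By \eqref{Pi} and \eqref{split}, $\psi'(x_n)\sim\tau/x_n^2$ and $r_+(x_n)\sim\kappa/x_n$. Keeping only the term of \eqref{hessian} which belongs to $x_n$, we obtain
\[
G\geq\frac{\tau}{4\kappa}\,\frac{dx_n^2}{x_n}
\]
outside a compact set. So the proper function $\sqrt{x_n}$ has bounded gradient there, and the metric is complete.

Along a ray in the interior of $\Delta_\tau$, the same bound and the Cauchy--Schwarz inequality show that the derivative of $U$ increases by a definite amount on each sufficiently distant dyadic interval. Hence $U$ grows faster than linearly. Together with the boundary behaviour, this makes the gradient of $U$ a diffeomorphism from the interior onto $\R^n$. The complex structure is therefore that of the toric variety described above.
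\end{proof}

\begin{rem}
Formula \eqref{hessian} is homogeneous, so the metric on $M_{k\tau}$ is isometric to $k$ times the metric on $M_\tau$. Its blow-down is thus found by letting $\tau\to0$. By \eqref{psi} and \eqref{split}, the term belonging to $x_n$ tends to $d\beta^2/(2\kappa\beta)$, and the other terms tend to the homogeneous extension of the Hessian on $\Delta$. So on the open orbit, the metrics in (i) converge to the K\"ahler cone over the Sasaki metric of Theorem~\ref{sasaki} with Reeb vector $\beta/\kappa$. For a flop, one partial fraction decomposition therefore gives the Sasaki--Einstein link, its Calabi--Yau cone, and the Ricci-flat metrics on both sides.
\end{rem}

\end{document}
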